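\documentclass[12pt,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Li}{\mathcal{L}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\title[Invariant measures and their projections]{Invariant Measures of Geodesic Flows on Surfaces are Determined by their Projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A measure invariant under the geodesic flow of a surface $M$ projects to a superposition of curves on $M$. Much is known about the size of this projection. We ask how much of the measure can be recovered from it. When $M$ is closed and negatively curved, or hyperbolic of finite area, we prove that
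\begin{description}
\item[(a)] the projection determines the measure, apart from the orientation of the geodesics;
\item[(b)] Liouville measure is the only invariant probability measure that projects to the normalized area;
\item[(c)] it is even the only one whose projection has a density in $H^{1/2}$, and on closed surfaces this exponent is sharp.
\end{description}
The proof treats the slices of the superposition as a transversal family of nonlinear projections. By (b), quantum unique ergodicity on a closed negatively curved surface is equivalent to its formally stronger version in phase space. Also, geodesics which equidistribute in position must equidistribute in direction.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The subject of the paper}
Let $\mu$ be a probability measure on the unit tangent bundle $SM$ of a negatively curved surface, invariant under the geodesic flow. Its image $\pi_*\mu$ under the base point map records where the geodesics go and forgets which way they point. We consider three questions.
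\begin{description}
\item[(Q1)] If $\pi_*\mu$ is the normalized area, must $\mu$ be the Liouville measure?
\item[(Q2)] Does $\pi_*\mu$ determine $\mu$, once orientations are ignored?
\item[(Q3)] How smooth can $\pi_*\mu$ be if $\mu$ is not the Liouville measure?
\end{description}
We answer all three. We are not aware of an earlier answer to any of them, even in constant curvature.

Our starting point is the method by which Simon and Taylor \cite{ST} studied the sum of a planar set and a curve. They cut a union of curves by a family of lines and read each cut as the image of the parameter set under a map $\Phi_t$. Because $\{\Phi_t\}$ is transversal, it behaves like the family of orthogonal projections. They use this to pass from the parameter set to the union, and we use it in the opposite direction.
\begin{itemize}
\item The slices of $\pi_*\mu$ are projections of a measure $m$ on the space of geodesics. If $\pi_*\mu$ is smooth, transversality shows that $m$ has no fine oscillation in the directions of these projections.
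\item With the two ends of a geodesic as coordinates, these directions fill an open quadrant. An argument of F.~and M.~Riesz type then prevents $m$ from concentrating on a product of two thin sets.
\item If $\mu$ is not the Liouville measure, part of $m$ does concentrate on such products, since a geodesic that is atypical in the future is also atypical in the past.
\end{itemize}
The results are stated in Section \ref{results}, and their hypotheses are discussed in Section \ref{sharp}. Sections \ref{slices} and \ref{proof} contain the proof.

\subsection{Background and motivation}
The quantum unique ergodicity conjecture of Rudnick and Sarnak \cite{RS} is stated in two forms. The first says that the densities $|\varphi_k|^2$ of Laplace eigenfunctions on a closed negatively curved manifold equidistribute. The second says that their microlocal lifts converge to Liouville measure. Limits of these lifts are invariant, so a positive answer to (Q1) makes the two forms equivalent. Advances on the conjecture include \cite{Lin,AN,DJN}.

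The same distinction occurs in arithmetic, where the passage from $M$ to $SM$ has required separate work. Compare \cite{LS} with \cite{Jak}, or see the discussion in \cite{ELMV} of Duke's theorem \cite{Du} on closed geodesics.

The closest earlier work on $\pi_*\mu$ begins with Ledrappier and Lindenstrauss \cite{LL}. They proved that on a closed surface the projection preserves dimension when $\dim\mu\le2$, and is absolutely continuous when $\dim\mu>2$. E.~J\"arvenp\"a\"a, M.~J\"arvenp\"a\"a and Leikas \cite{JJL} placed this in the transversality framework of Peres and Schlag \cite{PS}. They showed that if $\mu$ has finite $\beta$-energy with $\beta>2$, then
\begin{equation}\label{JJLbound}
\pi_*\mu\in H^{\gamma}(M)\qquad\text{for every }\gamma<(\beta-2)/2 .
\end{equation}
Hovila, the J\"arvenp\"a\"as and Ledrappier \cite{HJJL1,HJJL2} found singular projections at the critical dimension $2$. Thus the reduction of geodesics to a transversal family predates \cite{ST}. All these results concern the size or regularity of a superposition of curves, as do recent continuations of \cite{ST} such as \cite{ILT,LMT}. Theorem \ref{main} shows that the limit $1/2$ in \eqref{JJLbound} is reached by no invariant probability measure other than Liouville measure.

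For invariant \emph{distributions} there is no such rigidity. Paternain, Salo and Uhlmann \cite{PSU} and Guillarmou \cite{Gu} showed that every smooth function on a closed negatively curved surface is the projection of one.

Three more ideas are borrowed. The kernel in Lemma \ref{kernel} is a normal operator of the kind familiar from generalized Radon transforms \cite{GS}. Lemma \ref{peak} is a band-limited form of the peak functions used to prove the F.~and M.~Riesz theorem; see \cite{dLK,Br} for quantitative and microlocal versions of that theorem. The comparison of averages along asymptotic rays is Hopf's argument \cite{Ho}.

\subsection{Notation}
\begin{enumerate}
\item Throughout, $M$ is either a closed connected $C^\infty$ surface of negative curvature, or the quotient of the hyperbolic plane by a lattice in $\mathrm{PSL}_2(\R)$. We write $M=\Gamma\backslash\tM$, with $\tM$ simply connected, and identify functions and measures with their lifts. The curvature $K$ and its gradient are bounded, and $K\le-\alpha^2$ for some $\alpha>0$.
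\item The geodesic flow on $SM=\Gamma\backslash S\tM$ is $g_t$, the flip is $\iota v=-v$, the Liouville probability measure is $\Li$, and the area is $dA$. \emph{Invariant} means preserved by $g_t$, and \emph{even} means preserved by $\iota$.
\item We use $\widehat\psi(\xi)=\int\psi(x)e^{-2\pi ix\cdot\xi}dx$ and, on $\R^2$, $\psi_r(x)=r^{-2}\psi(x/r)$. The \emph{spectrum} of a bounded function is the support of its Fourier transform.
\item Fix $o\in\tM$, and let $v_\theta$, $\theta\in S^1$, be the unit vector at $o$ with angle $\theta$. For $v\in S\tM$, let $u(v)$ be the angle for which the rays of $v$ and $v_{u(v)}$ are asymptotic.
\end{enumerate}
We use the following classical facts; see \cite{Ho,HP,Ba}.

\begin{fact}\label{facts}
\begin{enumerate}
\item[(i)] The measure $\Li$ is ergodic.
\item[(ii)] The map $u:S\tM\to S^1$ is a $C^1$ submersion. The kernel of $du$ is spanned by the flow direction and the stable direction.
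\item[(iii)] Nonzero stable and unstable normal Jacobi fields never vanish. They satisfy $J'/J\le-\alpha$ and $J'/J\ge\alpha$, respectively.
\item[(iv)] For $v$ in a compact subset of $S\tM$ there is a uniformly bounded $t_v$ with $d(g_{t+t_v}v,g_tv_{u(v)})\le Ce^{-\alpha t}$ for $t\ge0$.
\end{enumerate}
\end{fact}

\section{Main results in negative curvature}\label{results}

Everything follows from one statement about signed measures.

\begin{theorem}[Half a derivative forces Liouville measure]\label{main}
Let $\nu$ be a finite signed Borel measure on $SM$ which is invariant and even. If $\pi_*\nu=\rho\,dA$ with $\rho\in H^{1/2}_{\rm loc}(\tM)$, then $\nu$ is a multiple of $\Li$.
\end{theorem}

\begin{theorem}[The projection determines the measure]\label{unique}
Let $\mu,\mu'$ be invariant probability measures on $SM$.
\begin{description}
\item[(a)] $\pi_*\mu=\pi_*\mu'$ if and only if $\mu+\iota_*\mu=\mu'+\iota_*\mu'$.
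\item[(b)] If $\pi_*\mu$ is the normalized area, or more generally has a density in $H^{1/2}_{\rm loc}$, then $\mu=\Li$.
\end{description}
\end{theorem}

\begin{proof}
Since $\pi\circ\iota=\pi$, the ``if'' part of (a) is clear. For the converse, apply Theorem \ref{main} to $\nu=\mu+\iota_*\mu-\mu'-\iota_*\mu'$, which has projection zero and total mass zero. In (b), Theorem \ref{main} gives $\mu+\iota_*\mu=2\Li$. Hence $\mu\ll\Li$, and $\mu=\Li$ by ergodicity.
\end{proof}

In particular, two ergodic measures with the same projection are equal or are time reversals of each other.

\subsection{Eigenfunctions}
Let $M$ be closed, and let $\varphi_k$ be $L^2$-normalized Laplace eigenfunctions with eigenvalues tending to infinity. Every subsequence has a further subsequence whose microlocal lifts converge to an invariant probability measure $\mu$ on $SM$. Along it, $|\varphi_k|^2dA\to\pi_*\mu$ weakly. If the $\varphi_k$ are real, $\mu$ is even. See \cite{Zw} for this background.

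\begin{corollary}[The two forms of quantum unique ergodicity agree]\label{que}
Suppose that $|\varphi_k|^2dA$ converges weakly to a measure $\lambda$.
\begin{description}
\item[(a)] If $\lambda$ is the normalized area, or merely has a density in $H^{1/2}(M)$, then the microlocal lifts converge to $\Li$.
\item[(b)] If the $\varphi_k$ are real, then the lifts converge, whatever $\lambda$ is. Their limit is the unique even invariant measure that projects to $\lambda$.
\end{description}
\end{corollary}

\begin{proof}
In both cases Theorem \ref{unique} allows only one subsequential limit.
\end{proof}

The corollary holds sequence by sequence. It does not decide whether the conjecture itself is true.

\subsection{Applications to geodesics}

\begin{corollary}[Position forces direction]
Let each $\gamma_k$ be a finite union of oriented closed geodesics, or let the $\gamma_k$ be geodesic segments with lengths tending to infinity. If the normalized length measures of $\gamma_k$ converge weakly to the normalized area, then the tangent vectors of $\gamma_k$ equidistribute in $SM$.
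\end{corollary}

\begin{proof}
The lifted measures are tight because their projections are. Each limit point is invariant and projects to the area, so it equals $\Li$.
\end{proof}

Theorem \ref{main} also has a dual form. Let $X$ be the generator of $g_t$.

\begin{corollary}[Approximation by functions of position]
If $M$ is closed, then every even continuous function on $SM$ is a uniform limit of functions $f\circ\pi+Xh$, with $f\in C^\infty(M)$ and $h\in C^\infty(SM)$ odd.
\end{corollary}

\begin{proof}
These functions are even. Let $\nu$ be an even signed measure which annihilates them. If $h$ is even, then $Xh$ is odd, so $\nu$ annihilates $Xh$ for all smooth $h$. Thus $\nu$ is invariant and $\pi_*\nu=0$, which gives $\nu=0$. Apply the Hahn--Banach theorem.
\end{proof}

\section{Sharpness of the hypotheses}\label{sharp}

\begin{remark}[The exponent]
Let $M$ be closed and $\gamma<1/2$. Then some invariant probability measure other than $\Li$ projects to a density in $H^\gamma$. Indeed, $\Li$ is the equilibrium state of $-\phi^u$, where $\phi^u$ is the unstable expansion rate \cite{BR}. Let $F$ be smooth and not cohomologous to a constant, and let $\mu_\eps\ne\Li$ be the equilibrium state of $-\phi^u+\eps F$. By the Gibbs property, $\mu_\eps$ and $\Li$ differ by at most a factor $Ce^{C\eps T}$ on Bowen balls of duration $T$. Taking $T=O(\log(1/r))$ and using invariance in the flow direction gives $\mu_\eps(B(v,r))\le Cr^{3-C\eps}$. Now apply \eqref{JJLbound} with $\eps$ small.
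\end{remark}

\begin{remark}[Curvature]
On a flat torus, the uniform measure on the vectors of any one direction is invariant and projects to the area. So (Q1) and (Q2) have negative answers there.
\end{remark}

\begin{remark}[Finite variation]
On a closed surface, the invariant distributions of \cite{Gu} have any prescribed smooth projection and lie in $H^{-s}(SM)$ for all $s>0$. Theorem \ref{main} shows that none of those with nonconstant projection is a measure.
\end{remark}

Our proof uses that $M$ has dimension two, and we make no claim in higher dimensions.

\section{Slices of a superposition of geodesics}\label{slices}
From now on, $\nu$ and $\rho$ are as in Theorem \ref{main}.

\subsection{Preparation}
Let $\G$ be the smooth surface of unoriented complete geodesics in $\tM$. The lift of $\nu$ is the product of arc length and a signed Radon measure on oriented geodesics, which is unchanged by reversing orientations. Let $m$ be the image of the latter measure in $\G$. Then $|m|$ corresponds in the same way to $|\nu|$, and
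\begin{equation}\label{super}
\int_{\G}\Big(\int_\gamma f\,d\ell\Big)dm(\gamma)=\int_{\tM}f\rho\,dA,\qquad f\in C_c(\tM).
\end{equation}

\begin{definition}[Patches]
Let $I_1,I_2\subset S^1$ be disjoint open arcs. The \emph{patch} $P\subset\G$ consists of the geodesics $\gamma$ which can be oriented so that $s:=u(-\dot\gamma)\in I_1$ and $u:=u(\dot\gamma)\in I_2$.
\end{definition}

Countably many patches cover $\G$. By Fact \ref{facts}(ii), $(s,u)$ is a $C^1$ chart on $P$, and we use it to regard $P$ as a rectangle in $\R^2$. At $\gamma\in P$, the vectors $\partial_s$ and $\partial_u$ correspond to a stable and an unstable normal Jacobi field $J^s,J^u$, which we view as scalar functions. The sign of $J^sJ^u$ does not depend on time or, by continuity, on $\gamma$. Replacing the coordinate $s$ by $-s$ if necessary, we assume that it is positive. By Fact \ref{facts}(iii),
\begin{equation}\label{sweep}
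J^u(t)/J^s(t)\ \text{ increases from $0$ to $\infty$, with positive derivative, as $t$ runs over $\R$.}
\end{equation}

The goal of this section is the following statement. Convolutions in it are taken in the coordinates $(s,u)$.

\begin{proposition}[No oscillation in a quadrant]\label{quadrant}
Let $\sigma\ll|m|$ be a finite measure on a patch $P$, and let $\widehat\psi\in C_c^\infty((0,\infty)^2)$. Then
$$\|\psi_r*\sigma\|_{L^1(\R^2)}\to0\qquad\text{as }r\to0.$$
\end{proposition}

\subsection{The transversal family}\label{family}
Fix $\gamma_0\in P$ and $A>0$. Use the Fermi coordinates $(t,y)\in\R^2$ on $\tM$, in which $\gamma_0$ is the axis $y=0$ and the vertical lines are the geodesics perpendicular to it. Choose a smooth chart $w$ on $\G$, centered at $\gamma_0$, whose differential at $\gamma_0$ equals that of $(s,u)$.

Put $I=(-A-1,A+1)$. For $w$ in a small disc $V$ about $0$, the geodesic $\gamma_w$ crosses each vertical line with $t\in I$ transversally and exactly once. Call the crossing point $(t,\Phi_t(w))$. The function $\Phi$ is smooth, and with a suitable orientation of the $y$-axis,
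\begin{equation}\label{lambda}
\lambda_t:=d\Phi_t(0)=(J^s(t),J^u(t))\in(0,\infty)^2 .
\end{equation}
A geodesic is smoothly determined by a point and a slope, so $w\mapsto(\Phi_t(w),\partial_t\Phi_t(w))$ is an injective immersion. This gives the \emph{transversality condition}
\begin{equation}\label{trans}
|\Phi_t(w)-\Phi_t(w')|+|\partial_t\Phi_t(w)-\partial_t\Phi_t(w')|\gtrsim|w-w'|
\end{equation}
on compact subsets of $I\times V\times V$. Each $\Phi_t$ is a submersion.

If $D(t)$ has only simple zeros, we write $\int b\,\delta(D)\,dt=\sum_{D(t)=0}b(t)/|D'(t)|$. For smooth compactly supported $b$, this depends smoothly on any parameters, by the implicit function theorem. For $b\in C_c^\infty(I\times V\times V)$ and $w\neq w'$, set
$$N_b(w,w')=\int b(t,w,w')\,\delta\big(\Phi_t(w)-\Phi_t(w')\big)\,dt .$$

\begin{lemma}[The transversality kernel at small scales]\label{kernel}
Let $\widehat\kappa\in C_c^\infty(\R^2\setminus\{0\})$. For $0<r\le1$,
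\begin{equation}\label{resc}
r^{-1}\big(\kappa_r*N_b(\cdot,w')\big)(w'+rx)=r^{-2}k(w',r,x),
\end{equation}
where $k$ is continuous in $(w',r)\in V\times[0,1]$, satisfies $|k|\le C(1+|x|)^{-3}$, and
$$k(0,0,\cdot)=\kappa*N^0,\qquad N^0(x)=\int b(t,0,0)\,\delta(\lambda_t\cdot x)\,dt .$$
\end{lemma}

\begin{proof}
Write $w=w'+\varrho\omega$ with $|\omega|=1$. Then $\Phi_t(w)-\Phi_t(w')=\varrho D$, where
$$D=\int_0^1d\Phi_t(w'+\tau\varrho\omega)\,\omega\,d\tau$$
is smooth up to $\varrho=0$. By \eqref{trans}, $|D|+|\partial_tD|\gtrsim1$ on the support of $b$, including at $\varrho=0$. Hence $N_b=\varrho^{-1}\Omega(w',\varrho,\omega)$ with $\Omega$ smooth and compactly supported on $V\times[0,\infty)\times S^1$.

Formula \eqref{resc} therefore holds with $k(w',r,\cdot)=\kappa*N_{w',r}$, where
$$N_{w',r}(x)=|x|^{-1}\Omega(w',r|x|,x/|x|).$$
This definition makes sense for $r=0$, and $N_{0,0}=N^0$. Since $r|x|$ is bounded on the support, the derivatives of $N_{w',r}$ of order $i\le2$ are $O(|x|^{-1-i})$ uniformly. They are continuous in $(w',r)$.

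Write $\kappa=\Delta\kappa'$ with $\kappa'$ a Schwartz function, and let $\zeta\in C_c^\infty(\R^2)$ equal $1$ near $0$. Then
$$k=\kappa*(\zeta N_{w',r})+\kappa'*\Delta\big((1-\zeta)N_{w',r}\big).$$
The two functions being convolved with $\kappa$ and $\kappa'$ are bounded by $C|\zeta(x)|/|x|$ and $C(1+|x|)^{-3}$. The bound on $k$ follows, and so does its continuity, by dominated convergence.
\end{proof}

The next lemma is the familiar gain of half a derivative for averages along curves. For real $c\in C_c^\infty(I\times V)$, put
$$T_cf(w)=\int c(t,w)f(t,\Phi_t(w))\,dt .$$

\begin{lemma}[Averaging over the slices]\label{half}
If $f\in H^{1/2}(\R^2)$ and $\widehat\kappa\in C_c^\infty(\R^2\setminus\{0\})$, then $\|\kappa_r*T_cf\|_2=o(r)$ as $r\to0$.
\end{lemma}

\begin{proof}
The kernel of $T_cT_c^*$ is $N_b$ with $b=c(t,w)c(t,w')$. By Lemma \ref{kernel} and Young's inequality, $g\mapsto\kappa_r*T_cT_c^*g$ has norm $O(r)$ on $L^2$. By the $TT^*$ identity,
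$$\|\kappa_r*T_cf\|_2\le Cr^{1/2}\|f\|_2 .$$
We can write $\kappa=\partial_1\kappa^1+\partial_2\kappa^2$ with each $\kappa^i$ of the same type as $\kappa$. Also $\partial_iT_cf=T_{\partial_ic}f+T_{c\,\partial_i\Phi}(\partial_yf)$. Hence
$$\|\kappa_r*T_cf\|_2\le Cr^{3/2}\|f\|_{H^1}.$$
Split $f\in H^{1/2}$ at frequency $1/r$. The high part has $L^2$ norm $o(r^{1/2})$, and the low part has $H^1$ norm $o(r^{-1/2})$. The two estimates give the claim.
\end{proof}

\subsection{Proof of Proposition \ref{quadrant}}
Since $\|\psi_r*\sigma\|_1\le\|\psi\|_1\|\sigma\|$, approximation in $L^1(|m|)$ reduces us to signed measures $\phi m$ with $\phi\in C_c(P)$. By a partition of unity, it is then enough to show that for every $\gamma_0\in P$ and $\eps>0$ there is a neighborhood $U$ of $\gamma_0$ with
\begin{equation}\label{local}
\limsup_{r\to0}\|\psi_r*(\phi m)\|_1\le\eps\int|\phi|\,d|m|\qquad\text{for all }\phi\in C_c(U).
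\end{equation}
By \eqref{sweep}, we can choose $A$ so that the support of $\widehat\psi$ lies in $\{\eta\lambda_t:\eta>0,\ |t|<A\}$. We use the notation of Section \ref{family}.

\medskip\noindent\textbf{Step 1: integrating the slices.}
Take $\chi\in C_c^\infty(I)$ equal to $1$ on $[-A,A]$, and $\beta\in C_c^\infty(V)$ equal to $1$ near $0$. Put $c(t,w)=\chi(t)\beta(w)$. Let $d_\gamma$ be the signed distance from $\gamma$, so that arc length on $\gamma$ is $\delta(d_\gamma)\,dA$. We claim that for almost every $w$,
\begin{equation}\label{identity}
T_c\rho(w)=\int_\G N(w,\gamma)\,dm(\gamma),\qquad N(w,\gamma)=\int c(t,w)\,\delta\big(d_\gamma(t,\Phi_t(w))\big)\,dt .
\end{equation}
Distinct geodesics are never tangent. So $N$ is well defined and smooth where $\gamma\ne\gamma_w$, and it vanishes for $\gamma$ outside a compact set.

To prove \eqref{identity}, let $g\in C_c^\infty(\R^2)$. The submersion $(t,w)\mapsto(t,\Phi_t(w))$ pushes $c(t,w)g(w)\,dt\,dw$ forward to $f\,dA$ for some $f\in C_c^\infty(\tM)$. Then $\int gT_c\rho\,dw=\int f\rho\,dA$. On the other hand,
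$$\int_\gamma f\,d\ell=\iint c\,g\,\delta\big(d_\gamma(t,\Phi_t(w))\big)\,dt\,dw=\int g(w)N(w,\gamma)\,dw .$$
Here the middle integral is over a surface in $(t,w)$-space, in which the possible line $\gamma_w=\gamma$ has measure zero. Now \eqref{super} and Fubini's theorem give \eqref{identity}.

For $w'\in V$ and $t\in I$ we can write $d_{\gamma_{w'}}(t,y)=(y-\Phi_t(w'))\,e(t,y,w')$, with $e$ smooth and positive and $e(t,y,0)=1$. Let $\beta'\in C_c^\infty(V)$ equal $1$ near the support of $\beta$, and extend it by zero to $\G$. Then $\beta'(\gamma)N(w,\gamma)$ is the kernel $N_b$ with
$$b(t,w,w')=\frac{c(t,w)\beta'(w')}{e(t,\Phi_t(w),w')},\qquad b(t,0,0)=\chi(t).$$
The remainder $(1-\beta')N$ is smooth and compactly supported. So \eqref{identity} becomes
\begin{equation}\label{reduced}
\int N_b(\cdot,w')\,dm(w')=T_c\rho+h,\qquad h\in C_c^\infty(V).
\end{equation}

\medskip\noindent\textbf{Step 2: choosing the multiplier.}
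Write $\delta(\lambda_t\cdot x)=\int e^{2\pi i\eta\lambda_t\cdot x}d\eta$, in the sense of distributions. By \eqref{sweep}, the substitution $\xi=\eta\lambda_t$ is injective and nonsingular for $\eta\ne0$. It shows that the Fourier transform of $N^0$ is given on the image by
$$\widehat{N^0}(\eta\lambda_t)=\frac{\chi(t)}{|\eta|\,|\det(\lambda_t,\partial_t\lambda_t)|}.$$
This is smooth and positive near the support of $\widehat\psi$. Define $\kappa$ by $\widehat\kappa=\widehat\psi/\widehat{N^0}$. In the notation of Lemma \ref{kernel}, $k(0,0,\cdot)=\psi$.

\medskip\noindent\textbf{Step 3: the estimate in the chart $w$.}
Convolve \eqref{reduced} with $r^{-1}\kappa_r$. The function $T_c\rho$ only involves $\rho$ on a compact set, so Lemma \ref{half} applies to it. Also $\|\kappa_r*h\|_2=O(r^2)$. Thus the result tends to zero in $L^2$. After multiplication by $\phi\in C_c(V)$ we obtain
$$\int\Big|\int\phi(w)\,r^{-2}k\Big(w',r,\frac{w-w'}r\Big)dm(w')\Big|\,dw\to0 .$$
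By Lemma \ref{kernel} and dominated convergence, for every $w'$,
$$\int\big|\phi(w'+rx)k(w',r,x)-\phi(w')k(w',0,x)\big|\,dx\to0 .$$
These integrals are uniformly bounded, and they vanish for $w'$ outside a compact subset of $V$. Integrating them against $|m|$ gives
$$\int\Big|\int r^{-2}k\Big(w',0,\frac{w-w'}r\Big)\phi(w')\,dm(w')\Big|\,dw\to0 .$$
Finally, $\|k(w',0,\cdot)-\psi\|_1\to0$ as $w'\to0$. This proves \eqref{local}, for arbitrary $\eps$, with the convolution taken in the chart $w$.

\medskip\noindent\textbf{Step 4: changing the chart.}
The transition map $\Theta:w\mapsto(s,u)$ is $C^1$, and $d\Theta(0)$ is the identity. Given a small $\eps'>0$, it therefore agrees near $0$ with a $C^1$ diffeomorphism of $\R^2$, again called $\Theta$, such that $\|d\Theta-\mathrm{Id}\|_\infty\le\eps'$. Then $|\Theta w-\Theta w'-(w-w')|\le\eps'|w-w'|$. As $\nabla\psi$ decays rapidly,
$$\int|\psi_r(\Theta w-\Theta w')-\psi_r(w-w')|\,dw\le C_\psi\eps'$$
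for all $r$ and $w'$. The Jacobian of $\Theta$ is at most $2$. Hence the norm in \eqref{local} is at most twice the corresponding norm in the chart $w$, plus $2C_\psi\eps'\int|\phi|\,d|m|$. This proves \eqref{local} and the proposition.\qed

\section{Proof of Theorem \ref{main}}\label{proof}

\subsection{Thin sets}

\begin{definition}[Thinness]
A subset $E$ of a line or circle is \emph{$(\delta,R)$-thin at scale $r$} if its open $r/R$-neighborhood meets every interval of length $r$ in a set of measure at most $\delta r$.
\end{definition}

The theorem follows from Proposition \ref{quadrant} and two lemmas, whose proofs come afterwards.

\begin{lemma}[Peak functions with positive spectrum]\label{peak}
There is an absolute constant $\delta_0>0$ with the following property. For every $R\ge1$ there is $\Lambda>1$ such that each set $E\subset\R$ which is $(\delta_0,R)$-thin at scale $1$ admits a continuous function $f$ with spectrum in $[1,\Lambda]$ satisfying
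$$|f|\le2\ \text{ on }\R,\qquad|f-1|\le\tfrac1{10}\ \text{ on }E.$$
\end{lemma}

\begin{lemma}[Both ends lie in thin sets]\label{ends}
Suppose that $\nu$ is not a multiple of $\Li$. Then there are a patch $P$, a probability measure $\sigma\ll|m|$ on $P$, and $R\ge1$ with the following property. For some arbitrarily small $r>0$ there is a closed set $E_r\subset S^1$, $(\delta_0,R)$-thin at scale $r$, such that
$$\sigma\{\gamma: u(-\dot\gamma)\in E_r\text{ and }u(\dot\gamma)\in E_r\}\ge\tfrac9{10}.$$
\end{lemma}

\begin{proof}[Completion of the proof of Theorem \ref{main}]
Suppose that $\nu$ is not a multiple of $\Li$. Take $P,\sigma,R$ from Lemma \ref{ends}, and $\Lambda$ from Lemma \ref{peak}. Choose a real $\widehat\psi\in C_c^\infty((0,\infty)^2)$ equal to $1$ near $[1,\Lambda]^2$.

Let $r$ be one of the scales in Lemma \ref{ends}. Read $E_r\cap I_1$ and $E_r\cap I_2$ in the coordinates $s$ and $u$, and dilate them by $1/r$. Lemma \ref{peak} gives functions $f_1,f_2$ for the resulting sets. Put
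$$H(s,u)=f_1(s/r)f_2(u/r).$$
Then $|H|\le4$ everywhere, and $\re H\ge0.79$ on a set of $\sigma$-measure at least $9/10$. Hence $\re\int H\,d\sigma\ge0.3$.

The spectrum of $H$ lies in $r^{-1}[1,\Lambda]^2$, so $H=\psi_r*H$. Since $\psi(-x)=\overline{\psi(x)}$,
$$0.3\le\Big|\int H\,d\sigma\Big|=\Big|\iint H\,\overline{\psi_r*\sigma}\,ds\,du\Big|\le4\|\psi_r*\sigma\|_1 .$$
For small $r$ this contradicts Proposition \ref{quadrant}.
\end{proof}

\subsection{Proof of Lemma \ref{peak}}
We may assume $E\neq\emptyset$. Let $h(x)=\max\{0,1-R\operatorname{dist}(x,E)\}$. This function is $R$-Lipschitz, equals $1$ on $E$, and has integral at most $\delta_0$ over each unit interval.

Fix a real even Schwartz function $p$ such that $\widehat p=1$ on $[-1,1]$ and $\widehat p=0$ outside $[-2,2]$. Choose the absolute constant $\delta_0$ so small that $\|p*h\|_\infty\le1/100$. Put $p^L(x)=Lp(Lx)$, and choose $L=L(R)\ge2$ so large that $\|p^L*h-h\|_\infty\le1/100$. Define a Schwartz function $q$ by
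$$\widehat q(\xi)=2\cdot\mathbf 1_{(0,\infty)}(\xi)\,\big(\widehat p(\xi/L)-\widehat p(\xi)\big).$$
Then $\re q=p^L-p$. So $W=q*h$ has spectrum in $[1,2L]$ and satisfies $|\re W-h|\le1/50$. In particular, $W$ takes values in the compact convex set
$$\mathcal D=\{z\in\mathbb C:|z|\le\|q\|_1,\ \re z\ge-1/50\},$$
which depends only on $R$. On $E$ we have $\re W\ge49/50$.

The function $z/(z+1/25)$ is holomorphic near $\mathcal D$ and vanishes at $0$. It has modulus at most $1$ on $\mathcal D$, and it is within $1/25$ of $1$ where $\re z\ge49/50$. By Runge's theorem, some polynomial $Q$ with $Q(0)=0$ approximates it within $1/25$ on $\mathcal D$. Then $f=Q(W)$ satisfies the required bounds. As $Q$ has no constant term, the spectrum of $f$ lies in $[1,2L\deg Q]$.\qed

\subsection{Proof of Lemma \ref{ends}}\ \smallskip

\noindent\textbf{Step 1: an observable which separates $\nu$ from $\Li$.}
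Both measures are even. So there is a real even function $F$, the sum of a constant and a function in $C_c^\infty(SM)$, with $\int F\,d\Li=0$ and $\int F\,d\nu\ne0$. Put
$$F_T(v)=\frac1T\int_0^TF(g_tv)\,dt .$$
Each $F_T$ is Lipschitz, and
\begin{equation}\label{shift}
|F_T(g_tv)-F_T(v)|\le2\|F\|_\infty|t|/T .
\end{equation}
By Birkhoff's theorem for the invariant measure $|\nu|$, the forward and backward averages of $F$ converge $|\nu|$-almost everywhere to a common limit $\overline F$. We have $\int\overline F\,d\nu=\int F\,d\nu\ne0$. After multiplying $F$ by a constant, we may assume that the even invariant set $Y=\{\overline F>4\}$ has positive $|\nu|$-measure.

Choose a patch $P$, and a compact subset of $P$ in which the geodesics tangent to $Y$ have positive $|m|$-measure. Let $\sigma$ be the normalized restriction of $|m|$ to these geodesics.

By Fact \ref{facts}(iv), for $v$ in a compact set $\mathcal K\subset S\tM$,
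\begin{equation}\label{hopf}
|F_T(v)-F_T(v_{u(v)})|\le C_{\mathcal K}/T .
\end{equation}
Ergodicity gives $F_T\to0$ $\Li$-almost everywhere. Since $u$ is a $C^1$ submersion onto $S^1$, \eqref{hopf} shows that $F_T(v_\theta)\to0$ for almost every $\theta$. Therefore
\begin{equation}\label{rare}
\omega(T):=|\{\theta\in S^1:F_T(v_\theta)\ge1\}|\to0\qquad\text{as }T\to\infty .
\end{equation}

\medskip\noindent\textbf{Step 2: the sets $E_r$.}
Let $j(\theta,t)$ solve $j''+Kj=0$ along the ray of $v_\theta$, with $j(\theta,0)=0$ and $j'(\theta,0)=1$. Primes denote derivatives in $t$. By comparison with constant curvature,
\begin{equation}\label{riccati}
j'\ge\alpha j\quad(t>0),\qquad j'\le\alpha_1j\quad(t\ge1)
\end{equation}
for some constant $\alpha_1$. We also need the distortion bound
\begin{equation}\label{distortion}
|\partial_\theta(1/j)|\le C_0,\qquad t>0,
\end{equation}
where we may take $C_0\geq1$. To see it, put $\dot\jmath=\partial_\theta j$. Then $(j\dot\jmath\,'-\dot\jmath j')'=-j^2\partial_\theta K$, and $|\partial_\theta K|\le Cj$. Integrating from $0$ and using $j'\ge\alpha j$ gives $|(\dot\jmath/j)'|\le Cj$. A second integration gives $|\dot\jmath/j|\le Cj$, which is \eqref{distortion}.

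Define $\tau(\theta,r)$ by $j(\theta,\tau(\theta,r))=1/r$. We only consider $r$ so small that $\tau\ge1$ for all $\theta$. For parameters $S,T$ to be chosen, let
$$G=\{v\in SM:d_M(\pi v,o)\le S,\ F_T(v)\ge3\},\qquad E_r=\{\theta:g_{\tau(\theta,r)}v_\theta\in G\}.$$

\medskip\noindent\textbf{Step 3: the sets $E_r$ are thin.}
We show that, given $S$, for every large $T$ there is $R$ such that $E_r$ is $(\delta_0,R)$-thin at scale $r$ for all small $r$.

Put $c_0=1/(2C_0)$. Let $\theta_0\in E_r$ and $t_0=\tau(\theta_0,r)$. On the arc $J=\{|\theta-\theta_0|<c_0r\}$, \eqref{distortion} gives $r/2\le1/j(\theta,t_0)\le2r$. By \eqref{riccati} it follows that
$$|\tau(\theta,r)-t_0|\le\alpha^{-1}\log2\quad\text{on }J,$$
and that the curve $\zeta(\theta)=g_{t_0}v_\theta$ has speed comparable to $1/r$ on $J$.

By \eqref{shift}, $F_T(\zeta(\theta))\ge5/2$ on $J\cap E_r$ if $T$ is large. Let $J^*$ be the set of points in the middle half of $J$ which lie within $r/R$ of $E_r$. Take $R>4/c_0$, and large compared with the Lipschitz constant of $F_T$. Then
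$$F_T(\zeta(\theta))\ge2\qquad\text{for }\theta\in J^* .$$

The curve $\zeta(J)$ has bounded length and $\zeta(\theta_0)\in G$. So some $\mathsf g\in\Gamma$ moves it into a compact set $\mathcal K\subset S\tM$ depending only on $S$. Put $U(\theta)=u(\mathsf g\zeta(\theta))$. This map is injective, because distinct rays from $\mathsf go$ are not asymptotic.

The tangent vectors of $\mathsf g\zeta$ are normal Jacobi data with $\alpha\le j'/j\le\alpha_1$. By Fact \ref{facts}(ii) and (iii), the closed cone of such vectors meets the kernel of $du$ only at zero. Compactness of $\mathcal K$ then gives $|U'|\ge(C_Sr)^{-1}$. For large $T$, \eqref{hopf} shows that $F_T(v_{U(\theta)})\ge1$ on $J^*$. Hence
$$|J^*|\le C_S\,r\,\omega(T).$$
Let $\theta_0$ run over a maximal $c_0r/4$-separated subset of $E_r$. The sets $J^*$ cover the $r/R$-neighborhood of $E_r$, and only boundedly many of them meet a given arc of length $r$. The claim follows from \eqref{rare}.

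\medskip\noindent\textbf{Step 4: the sets $E_r$ capture both ends.}
Let
$$G'=\{v\in SM:d_M(\pi v,o)\le S-1,\ F_T(v)\ge4\}.$$
Then $|\nu|(Y\setminus G')\to0$ as $S,T\to\infty$. Let $D(v)$ be the upper density of the set of times $t>0$ with $g_tv\notin G'$. Birkhoff's theorem gives $\int_YD\,d|\nu|=|\nu|(Y\setminus G')$.

The function $D$ is constant on orbits, so each geodesic has two values $D^\pm(\gamma)=D(\pm\dot\gamma)$. The measure $\sigma$ is a multiple of a compactly supported restriction of $|m|$, and $|\nu|$ is even. Therefore
\begin{equation}\label{freq}
\int(D^++D^-)\,d\sigma\le C_\sigma|\nu|(Y\setminus G'),
\end{equation}
where $C_\sigma$ does not depend on $S$ or $T$. Fix $S$, and then $T$, so large that the right side is less than $\alpha/(10\alpha_1)$ and Step 3 applies. This also fixes $R$.

Let $\theta=u(\pm\dot\gamma)$ be an end of $\gamma$. By Fact \ref{facts}(iv) and the uniform continuity of $F_T$, the times $t$ with $g_tv_\theta\notin G$ have upper density at most $D^\pm(\gamma)$. Substitute $\ell=\log j(\theta,t)$. By \eqref{riccati}, the set of $\ell>0$ with $\theta\notin E_{e^{-\ell}}$ has upper density at most $(\alpha_1/\alpha)D^\pm(\gamma)$. Fatou's lemma for bounded functions and \eqref{freq} now give
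$$\limsup_{N\to\infty}\frac1N\int_0^N\sigma\{\gamma:\text{some end of $\gamma$ lies outside }E_{e^{-\ell}}\}\,d\ell<\frac1{10}.$$
So the integrand is less than $1/10$ for some arbitrarily large $\ell$. The scales $r=e^{-\ell}$ have the required property.\qed

\end{document}
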